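\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}{Notation}

\title{Generic ergodicity of area-preserving surface diffeomorphisms in the $C^{1+\alpha}$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is an absolute constant $\alpha_0>0$ such that, on any closed connected surface and for any $\alpha\in[0,\alpha_0)$, a generic element of the $C^{1+\alpha}$ closure of the smooth area-preserving diffeomorphisms is ergodic. The same holds for Hamiltonian diffeomorphisms.

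This follows from a perturbation theorem with polynomial bounds. Any smooth area-preserving diffeomorphism can be made nearly ergodic by a perturbation of size $\eps$ in $C^1$ and of size at most a fixed power of $1/\eps$ in $C^2$.

Generic ergodicity was previously known in the $C^0$ and $C^1$ topologies. By KAM theory it fails in $C^r$ for large $r$.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected surface with a smooth area form $\mu$ of total mass one. A diffeomorphism $f$ preserving $\mu$ is \emph{ergodic} if
\begin{equation}\label{eqErgodic}
\frac1T\sum_{j=0}^{T-1}\phi\circ f^j\longrightarrow\int_M\phi\,d\mu\qquad\text{in }L^2(\mu)
\end{equation}
for every continuous function $\phi$. Whether \eqref{eqErgodic} holds for a typical $f$ is a classical question, and the answer depends on the regularity of the maps considered.

Oxtoby and Ulam \cite{OU} proved that a generic volume-preserving homeomorphism is ergodic. For large $r$, on the other hand, Moser's twist theorem \cite{Moser} gives a $C^r$-open set of area-preserving diffeomorphisms with invariant discs. Herman \cite{Herman} showed that such invariant circles need not persist under $C^r$-small perturbations when $r<3$. Thus KAM theory does not decide the question in low regularity.

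In the $C^1$ topology, Bonatti and Crovisier \cite{BC} proved that a generic volume-preserving diffeomorphism is transitive. Avila, Crovisier and Wilkinson \cite{ACW} proved that it is ergodic if it has positive entropy. On surfaces this covers only Anosov maps, by the Ma\~n\'e--Bochi theorem \cite{Bochi}. The recent preprint \cite{C1} removes the entropy hypothesis, and so settles the $C^1$ problem. It is the closest result to ours. To our knowledge the problem was open in every topology $C^r$ with $1<r<3$.

The passage from $C^1$ to $C^{1+\alpha}$ meets a familiar obstacle. The $C^1$ distance is insensitive to rescaling, so a $C^1$ construction may take place at as small a scale as is convenient. The lemmas that originate with Pugh \cite{Pugh} linearise the dynamics along at least $1/\eps$ iterates to produce a perturbation of size $\eps$, and this may force a scale exponentially small in $1/\eps$. A perturbation that is small in $C^{1+\alpha}$ can only use scales that are polynomial in $\eps$. We give a construction in which every scale and every time is polynomial.

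In Section \ref{secReturns} we control the close returns of a randomly perturbed map. We deduce that a single diffeomorphism can simulate, for a polynomially long time, a Markov chain in which a small independent noise is added at each step. The noise is far too weak to spread orbits over $M$ by diffusion in that time. The rest of the paper therefore builds a map for which the mixing time is insensitive to the strength of the noise.

In Section \ref{secShears} we construct the local mechanism, a random composition of horizontal and vertical shears of a square. Whatever the dynamics does outside the square, a set that is nearly invariant, and is resolved at some polynomial scale, is with high probability nearly empty or nearly full in the square.

In Section \ref{secTowers} we construct disjoint towers along which these shears can be inserted by a small perturbation. Their bases form a connected network that is met by most orbits. On a surface such a network cannot be kept away from its own iterates, and most of the work lies in resolving the crossings. Finally, in Section \ref{secProof}, we combine these constructions.

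Several ideas are adapted from earlier work. Independent random perturbations supported in small balls are also used in \cite{C1}, and the long-time behaviour of the iterates of one random surface map is studied in \cite{DFO}. Estimating close returns by perturbing at an isolated point of the orbit is in the spirit of Kaloshin and Hunt \cite{KH}. The use of the two-point motion is standard for independent compositions of random maps, including alternating shears; see \cite{DKK,BCZG,DD}. We reduce to independent compositions by a random colouring, as in the decoupling and colour-coding methods \cite{dlPG,AYZ}. Spreading a perturbation along an orbit goes back to \cite{Pugh}, and Section \ref{secTowers} is a quantitative substitute for the topological towers of \cite{BC}. None of the theorems of these papers is needed in the proofs.

\medskip
We end this section by fixing the spaces and stating the results.

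\begin{definition}
For $\alpha\in[0,1)$, let $\cD^{1+\alpha}$ be the closure, in the space of $C^{1+\alpha}$ diffeomorphisms of $M$, of the set of smooth diffeomorphisms preserving the form $\mu$. Let $\mathcal H^{1+\alpha}$ be the closure of the smooth Hamiltonian diffeomorphisms.
\end{definition}

Both are Baire spaces in the $C^{1+\alpha}$ topology. By Zehnder's smoothing theorem \cite{Zehnder}, $\cD^{1+\alpha}$ contains every $C^2$ diffeomorphism preserving $\mu$, and $\cD^1$ contains every $C^1$ one.

\begin{theorem}\label{thmGeneric}
There is an absolute constant $\alpha_0>0$ such that, for every $M$ and every $\alpha\in[0,\alpha_0)$, the ergodic diffeomorphisms form a dense $G_\delta$ subset of $\cD^{1+\alpha}$, and likewise of $\mathcal H^{1+\alpha}$.
\end{theorem}

In particular, for a generic element almost every orbit is equidistributed, and no invariant curve separates the surface. The value of $\alpha_0$ given by the proof is very small, and we do not determine the exponent at which generic ergodicity fails.

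Theorem \ref{thmGeneric} is deduced by interpolation from the following statement.

\begin{theorem}\label{thmPerturb}
There is an absolute constant $C_*$ with the following property. Let $f$ be a smooth diffeomorphism preserving $\mu$, let $\phi:M\to[-1,1]$ be measurable with mean zero, and let $\eta>0$. For every sufficiently small $\eps>0$ there are a smooth diffeomorphism $g$, with $gf^{-1}$ Hamiltonian, and an integer $T\le\eps^{-C_*}$ such that
\[
d_{C^1}(g,f)\le\eps,\qquad\|g\|_{C^2}\le\eps^{-C_*},\qquad
\Big\|\frac1T\sum_{j=0}^{T-1}\phi\circ g^j\Big\|_{L^2}\le\eta.
\]
\end{theorem}

\section{Close returns of perturbed orbits}\label{secReturns}

The aim of this section is to prove Propositions \ref{propReturns} and \ref{propSimulate}. The first concerns returns along which the derivative stays moderate. The second removes this restriction, using the fact that a large derivative spreads the noise.

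\subsection{Conventions}

We fix a Riemannian metric with area form $\mu$. For each $z\in M$ we fix an area-preserving chart centred at $z$ and isometric at $z$, with radius and derivative bounds independent of $z$. We call it the \emph{chart at $z$}. Derivatives at nearby points are compared in these charts.

\begin{notation}
Unless otherwise stated, a \emph{map} is a smooth diffeomorphism of $M$ preserving $\mu$. We write $[g]$ for the larger of the $C^2$ norms of $g$ and $g^{-1}$. The letter $C$ denotes an absolute constant, which may change from line to line. The constants implied by $\lesssim$ and $O(\cdot)$ may depend on $M$, and later on the map $f$ and a parameter $\delta$.
\end{notation}

We often use that $\|A^{-1}\|=\|A\|$ for $A\in SL_2(\mathbb R)$. All comparisons between nearby orbits rest on Lemma \ref{lemLinear} in the Appendix.

\subsection{Tame returns}

\begin{definition}
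The orbit segment $(x,m)$ is \emph{$P$-tame} for $g$ if $1\le m\le P$ and $\|Dg^j(x)\|\le P$ for $0\le j\le m$.
\end{definition}

\begin{notation}
Let $C_1$ be a sufficiently large absolute constant. For large $P$ set
\[
t_1=P^{-C_1},\qquad t_2=t_1^{20},\qquad r(P)=t_2^{11}.
\]
Let $Z_P(g)$ be the set of $x$ such that $d(g^mx,x)<r(P)$ for some $P$-tame segment $(x,m)$.
\end{notation}

We first show that a tame orbit cannot approach its starting point gradually. The exponents $C$ in the proof do not depend on $C_1$.

\begin{lemma}\label{lemDrop}
Let $[g]\le P$ and $x\in Z_P(g)$, and write $d_j=d(g^jx,x)$. Then there are $t\in\{t_1,t_2\}$ and a $P$-tame segment $(x,q)$ such that
\[
d_q<t^{10},\qquad d_j\ge t\quad\text{for }0<j<q.
\]
\end{lemma}

\begin{proof}
Write $x_j=g^jx$, and let $(x,m)$ be $P$-tame with $d_m<t_2^{11}$. Applying Lemma \ref{lemLinear} to the orbit of $x_m$ shows that $(x,2m)$ is $P^3$-tame. Suppose that the conclusion fails.

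For $i=1,2$ let $S_i=\{1\le j\le m:d_j<t_i\}$ and $p_i=\gcd S_i$. Then $p_1\mid p_2\mid m$. We claim that
\begin{equation}\label{eqGcd}
t_i^{10}\le d_{p_i}\le P^Ct_i.
\end{equation}
The lower bound follows from our supposition, since $p_i\le\min S_i$. For the upper bound, write $p_i$ as a signed sum of elements of $S_i$. Order the terms so that the partial sums stay in $[0,2m]$, by adding a positive term whenever the sum is less than $m$ and a negative one otherwise, as long as both kinds remain. After erasing loops we have a walk from $0$ to $p_i$ in $[0,2m]$ with at most $2m$ steps. By Lemma \ref{lemLinear}, $d(x_{j+q},x_j)\le P^Ct_i$ whenever $q\in S_i$ and $0\le j\le 2m-q$. Summing along the walk gives \eqref{eqGcd}.

Work in the chart at $x$. For $p=p_i$ put $v_i=x_p-x_0$ and $A_i=Dg^p(x)$. If $lp\le m$, then
\begin{equation}\label{eqExpand}
\begin{aligned}
Dg^{lp}(x)&=A_i^l+O(P^C|v_i|),\\
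x_{lp}-x_0&=(I+A_i+\dots+A_i^{l-1})v_i+O(P^C|v_i|^2).
\end{aligned}
\end{equation}
Indeed, for $j<l$ the points $x_{jp}$ lie within $P^C|v_i|$ of $x$, so $Dg^p(x_{jp})=A_i+O(P^C|v_i|)$. Products of consecutive matrices $Dg^p(x_{jp})$ are bounded by $P^C$, and the first line follows by telescoping. For the second, sum the identities $x_{(j+1)p}-x_{jp}=Dg^{jp}(x)v_i+O(P^C|v_i|^2)$.

Apply \eqref{eqExpand} with $i=1$ and $l=p_2/p_1$. Since $|v_2|\le P^C|v_1|^2$ by \eqref{eqGcd}, we obtain $|(I+\dots+A_1^{l-1})v_1|\le P^C|v_1|^2$. Multiplying by $A_1-I$ gives $|(A_2-I)v_1|\le P^C|v_1|^2$. Hence
\[
|2-\operatorname{tr}A_2|=|\det(A_2-I)|\le P^Ct_1,
\]
and both eigenvalues of $A_2$ lie within $P^Ct_1^{1/2}$ of $1$.

Now take $i=2$ and $l=m/p_2\le P$. The matrix $I+\dots+A_2^{l-1}$ has determinant at least $1/2$ and norm at most $P^C$. Therefore
\[
d_m\ge P^{-C}|v_2|-P^C|v_2|^2>t_2^{11},
\]
which is a contradiction.
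\end{proof}

\begin{proposition}\label{propReturns}
For large $P$ there is a random Hamiltonian map $k$, whose law depends only on $M$ and $P$, with $d_{C^2}(k,\id)\le1/P$ and the following property. If $[g]\le P^{1/2}$ then, with probability at least $1-1/P$, the set $Z_P(kg)$ is covered by finitely many discs whose radii sum to at most $1/P$.
\end{proposition}

\begin{proof}
For $t\in\{t_1,t_2\}$ take a maximal $t/100$-separated set in $M$. At each of its points $z$, cut off a linear Hamiltonian in the chart at $z$. This gives a map supported in $B(z,t/10)$ that translates $B(z,t/20)$ by a vector $\zeta$. We take the vectors $\zeta$ independent and uniform in $[-t^3,t^3]^2$. Let $k^{(t)}$ be the composition of these maps in some fixed order. Their supports have bounded overlap, so any partial composition moves points by $O(t^3)$ and is within $O(t)$ of the identity in $C^2$. Set $k=k^{(t_2)}k^{(t_1)}$.

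Fix $t$, $y\in M$ and $q\ge1$, and write $y_j=(kg)^jy$. We claim that the event
\begin{equation}\label{eqDropEvent}
d(y_q,y)\le t^9,\qquad d(y_j,y)\ge t/2\quad\text{for }0<j<q
\end{equation}
has probability $O(t^{12})$. Choose a factor of $k^{(t)}$ centred within $t/100$ of $y$, with vector $\zeta$, and condition on all the other factors of $k$. Those applied after it move points by $O(t^3)$. So on \eqref{eqDropEvent} the orbit avoids the support of this factor during the first $q-1$ steps, and is translated by it in the last step. Thus $y_q=\Gamma(y^*+\zeta)$, where the point $y^*$ and the area-preserving map $\Gamma$ do not depend on $\zeta$. The probability is therefore $O(t^{18}/t^6)$, as claimed.

For each $t$, let $y$ range over a $t^{10}$-net with $O(t^{-20})$ points. By Lemmas \ref{lemDrop} and \ref{lemLinear}, $Z_P(kg)$ is covered by those discs $B(y,t^{10})$ for which \eqref{eqDropEvent} holds with some $q\le P$. The expected sum of their radii is $O(Pt_1^2)$, and Markov's inequality completes the proof.
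\end{proof}

\subsection{Simulating a Markov chain}

We cut $M$, once and for all, into finitely many pieces with piecewise smooth boundaries, each contained in an area-preserving chart.

\begin{notation}
Let $X=(0,1)^2$ and $X_\beta=[\beta,1-\beta]^2$. Let $\chi_\beta\in C_c^\infty(X)$ be equal to $1$ on $X_{\beta/2}$, with derivatives of order $j\le3$ bounded by $C\beta^{-j}$. The field of a Hamiltonian $H$ is $(\partial_yH,-\partial_xH)$.
\end{notation}

\begin{notation}\label{notNoise}
For a large integer $T$ set
\[
P=T^{40},\qquad r=r(P),\qquad s=s(T)=r^2,\qquad\theta=T^{-3}.
\]
The \emph{squares} are the grid squares of side $s$ in each piece that lie at distance at least $r$ from its boundary. We identify each square with $X$, and call $X_\theta$ its \emph{core}.

The random map $\kappa$ acts on each square as the time-one map of $\theta^3(\zeta_1y-\zeta_2x)\chi_\theta$, with $\zeta$ uniform in $[-1,1]^2$ and chosen independently for each square. It is the identity elsewhere.
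\end{notation}

The map $\kappa$ translates each core by $\theta^3s\zeta$, and
\[
d_{C^1}(\kappa,\id)\lesssim\theta,\qquad[\kappa]\lesssim1/s.
\]
The cores cover all of $M$ except for area $O(\theta)$.

Given a map $g'$, the \emph{chain of $g'$} is the stationary Markov chain $(x_j)$ in which $x_0$ has law $\mu$ and the transition from $x$ has the law of $g'(\kappa x)$. In the chain the noise is resampled at every step. Along an orbit of $g'\kappa$ it is not.

\begin{proposition}\label{propSimulate}
Let $T$ be large. Suppose that $[g]\le T$, $\mu(Z_P(g))\le T^{-3}$ and $d_{C^1}(g',g)\le s$. Then the chain of $g'$ can be coupled with $\kappa$, independent of $x_0$, so that with probability at least $1-1/T$ we have $x_j=(g'\kappa)^jx_0$ for $0\le j\le T$, and these points lie in the cores of distinct squares.
\end{proposition}

\begin{proof}
The chain and the orbit have the same law until a square is visited twice. So it is enough to prove the last assertion for the chain. We may realise the chain by using, at step $j$, a single vector $\zeta^{(j)}$ in all the squares.

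The probability that some $x_j$, $j\le T$, misses the cores is $O(T^{-2})$. By stationarity it remains to show that, with probability $1-O(T^{-3})$, the chain does not return to its initial square by time $T$ while staying in the cores. The squares contained in $Z_P(g)$ have total area at most $T^{-3}$. We may therefore condition on $x_0\in S$, where the square $S$ contains a point $c\notin Z_P(g)$.

Let $\tau$ be the first $j\le T$ with $\|Dg^j(c)\|\ge T^{30}$, or $\tau=T$ if there is none. The segment $(c,\tau)$ is $P$-tame. All the squares within $P^5s$ of $g^jc$ belong to one piece. Near $g^jc$, a step from a core is therefore given by the single smooth map $g_j=g'(\,\cdot+\theta^3s\zeta^{(j)})$. Apply Lemma \ref{lemLinear} with $\eta_0=\eta_1=Ps$. While the chain stays in the cores,
\[
d(x_j,g^jc)\le P^5s<r/2\qquad(j\le\tau).
\]
As $c\notin Z_P(g)$, there is no return to $S$ up to time $\tau$.

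Suppose that $\tau<T$, and condition on $\zeta^{(0)},\dots,\zeta^{(\tau-1)}$. The derivative of $g_{\tau-1}\cdots g_0$ on $S$ is within $1$ of $Dg^\tau(c)$. Slicing $S$ along the most expanded direction, we see that the chain reaches any given square at time $\tau$, through the cores, with probability $O(T^{-30})$. After the next translation, the law of the chain restricted to such paths has density $O(T^{-30}\theta^{-6}s^{-2})$. The later steps preserve area, so this bound persists. The probability of lying in $S$ at any given later time is thus $O(T^{-12})$, and we sum over at most $T$ times.
\end{proof}

\section{Random shears of a square}\label{secShears}

Throughout this section we work on $X$, with Lebesgue measure $|\cdot|$. We fix $\delta\in(0,1/10)$ and an integer $K\ge1$, and we take $\eps$ small in terms of both.

\subsection{The map \texorpdfstring{$h$}{h}}

For $\xi,\xi',\xi''\in[-1,1]$, let $b$ and $a$ be the time-one maps of
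\[
\eps\,\xi y\,\chi_\delta\qquad\text{and}\qquad\eps^5(\xi'y+\tfrac12\xi''y^2)\chi_{\eps^2}.
\]
Both vector fields have $C^1$ norm $O(\eps)$. Moreover
\begin{equation}\label{eqShears}
b(x,y)=(x+\eps\xi,y),\qquad a(x,y)=(x+\eps^5(\xi'+\xi''y),y),
\end{equation}
whenever the point or its image lies in $X_\delta$ or $X_{\eps^2}$ respectively. Changing the signs of the parameters inverts the maps.

\begin{notation}
Let $N=\lceil\eps^{-40}\rceil$. Divide $X$ into $N$ horizontal \emph{rows}, and identify the $j$th row with $X$ by $(x,y)\mapsto(x,Ny-j)$. Let $a^H,b^H$ act as $a,b$ in each row. Define $a^V,b^V$ on the $N$ vertical \emph{columns} by exchanging $x$ and $y$. All the parameters in all the rows and columns are independent and uniform in $[-1,1]$. Set
\[
h^H=a^Hb^H,\qquad h^V=b^Va^V,\qquad h=h^Vh^H.
\]
\end{notation}

The transformation $F$ below will be a first return map, about which we know nothing except that it is independent of $h$.

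\begin{proposition}\label{propShears}
Let $F$ be an invertible measure-preserving transformation of $X$, and let $\cP$ be a partition of $X$ into at most $\eps^{-K}$ measurable sets. With probability at least $1-e^{-1/\eps}$, every union $A$ of atoms of $\cP$ with
\[
|A\sd(Fh)^{-1}A|\le\eps^2
\]
satisfies $\min(|A|,1-|A|)\le C\delta$.
\end{proposition}

It is essential that $K$ is arbitrary, so that the atoms may be much smaller than the width of a row.

\subsection{The two-point motion}

We call $h^Hz$ the \emph{midpoint} of the passage from $z$ to $hz$. The row and the column of the midpoint are the two strips whose parameters are used in the passage. Let $\cR$ be the set of points that lie in the copy of $X_{\eps^2}$ both in their row and in their column. Then $|X\setminus\cR|\le8\eps^2$.

For measurable $S\subset\cR$ define a random contraction of $L^2(X)$ by
\[
V_Sv(z)=\one_S(h^Hz)\,v(hz).
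\]
We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm.

\begin{lemma}\label{lemTwoPoint}
The operator $\overline V=\EE V_S$ has a kernel bounded by $\eps^{-10}$, and $\|\overline V\|_\HS\le\eps^{-5}$. Moreover, on $L^2(X\times X)$,
\[
\big\|\EE[V_S\otimes V_S]-\overline V\otimes\overline V\big\|\le\eps^{17}.
\]
\end{lemma}

\begin{proof}
Condition on $b^H$, $b^V$ and the parameters $\xi''$. If the midpoint lies in $\cR$ then, by \eqref{eqShears}, the parameters $\xi'$ of its row and column translate the two coordinates independently and uniformly over intervals of length $2\eps^5$. As $b^V$ preserves area, the kernel is at most $\eps^{-10}$. Its integral is at most one, which gives the Hilbert--Schmidt bound.

Let $Q^H$ be the Markov operator on $L^2(X\times X)$ that moves both points by the same copy of $h^H$. Let $\overline Q^H$ move them by independent copies, and define $Q^V,\overline Q^V$ similarly. All four preserve Lebesgue measure. We must estimate
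\[
Q^H\one_{S\times S}Q^V-\overline Q^H\one_{S\times S}\overline Q^V.
\]
Pairs in $S\times S$ that share neither a row nor a column contribute equally to the two terms. Split the other pairs into $\Sigma_1$, where their separation satisfies $|\Delta x|\le|\Delta y|$, and the remainder $\Sigma_2$. Note that $|\Delta x|\le1/N$ on $\Sigma_1$.

Starting from two distinct points, either horizontal operator leads to $\Sigma_1$ with probability at most $1/(\eps^5N)$. Indeed, if the points use independent parameters, this follows from $|\Delta x|\le1/N$ by varying one $\xi'$. Otherwise let $(w_1,w_2)\neq0$ be their separation after $b^H$. Arrival in $\Sigma_1$ then requires
\[
|w_1+\eps^5N\xi''w_2|\le|w_2|,
\]
and we vary $\xi''$.

By the Cauchy--Schwarz inequality, $Q^H\one_{\Sigma_1}$ and $\overline Q^H\one_{\Sigma_1}$ therefore have norm at most $(\eps^5N)^{-1/2}$. The map $(h^V)^{-1}$ has the law of $h^H$ with the coordinates exchanged. Taking adjoints, the same bound holds for $\one_{\Sigma_2}Q^V$ and $\one_{\Sigma_2}\overline Q^V$. Finally, $4(\eps^5N)^{-1/2}\le\eps^{17}$.
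\end{proof}

\subsection{Replacing one passage by its mean}

\begin{notation}
Write $U_Fv=v\circ F$, and similarly for other transformations. Let $R=Fh$, so that $U_R=U_hU_F$. Set
\[
\cL=U_R^K\,(U_h-\EE U_h)\,U_F\,U_R^K,\qquad\Theta=\sup_u|\langle u,\cL u\rangle|,
\]
where $u$ ranges over the $\cP$-measurable functions with values $\pm1$.
\end{notation}

\begin{lemma}\label{lemTheta}
With probability at least $1-e^{-1/\eps}$ we have $\Theta\le C_K\eps^2$, where $C_K$ depends only on $K$.
\end{lemma}

\begin{proof}
The quantity $\langle u,\cL u\rangle$ is the difference of two averages of $u(z)u(z^*)$, where $z$ is uniform and $z^*$ is the end of a path that starts at $z$ and makes $2K+1$ passages, each followed by $F$. In the first average every passage uses $h$. In the second, the middle passage uses an independent copy of $h$, over which we also average.

Call a path \emph{simple} if its midpoints lie in $\cR$, in distinct rows and in distinct columns. We claim that in both cases the path fails to be simple with probability at most $C_K\eps^2$, the probability being taken over $z$ and all the parameters. Each midpoint is uniformly distributed, so it misses $\cR$ with probability at most $8\eps^2$. Now reveal the parameters as the path meets them. After a passage through a new row and a new column, with midpoint in $\cR$, the position has conditional density at most $\eps^{-10}$. This remains true after applying $F$. So the next row is an old one with probability at most $C_K\eps^{-10}/N$. If it is new, the next midpoint lies in $\cR$ and in an old column with probability at most $C_K\eps^{-5}/N$. This proves the claim.

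Colour the rows and columns independently and uniformly with the colours $1,\dots,2K+1$. Let $S_j$ be the set of points of $\cR$ whose row and column both have colour $j$, and let $V_j=V_{S_j}$. Given the colouring, the $V_j$ are \emph{independent}. Define $\cL'=Y_-(V_{K+1}-\EE V_{K+1})Y_+$, where the mean is taken with the colouring fixed and
\[
Y_-=V_1U_F\cdots V_KU_F,\qquad Y_+=U_FV_{K+2}U_F\cdots V_{2K+1}U_F.
\]
A given path has its $j$th midpoint in $S_j$ for every $j$ with probability $(2K+1)^{-2(2K+1)}$ if it is simple, and with probability zero otherwise. Averaging $\cL'$ over the colouring therefore gives this constant times the contribution of the simple paths to $\cL$. If $\Pi$ is the orthogonal projection onto the $\cP$-measurable functions, it follows that
\begin{equation}\label{eqDecouple}
\EE\Theta\le C_K\eps^2+C_K\,\EE\|\Pi\cL'\Pi\|_\HS.
\end{equation}

Fix the colouring. The map $Z\mapsto\EE[V_jZV_j^*]$ acts on the kernel of $Z$ as $\EE[V_j\otimes V_j]$, and does not increase the operator norm. If $\|Z\|\le1$, Lemma \ref{lemTwoPoint} gives
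\[
\|\EE[V_jZV_j^*]\|_\HS\le\eps^{-5}+\eps^{17}\|Z\|_\HS,
\]
and the same holds with $V_j^*$ in place of $V_j$. Conjugation by $U_F$ preserves both norms. As $\|\Pi\|_\HS\le\eps^{-K/2}$, the operators
\[
Z_+=\EE[Y_+\Pi Y_+^*],\qquad Z_-=\EE[Y_-^*\Pi Y_-]
\]
have Hilbert--Schmidt norm at most $3\eps^{-5}$. With $D=V_{K+1}-\EE V_{K+1}$, independence and Lemma \ref{lemTwoPoint} now yield
\[
\EE\|\Pi\cL'\Pi\|_\HS^2=\operatorname{tr}\big(Z_-\,\EE[DZ_+D^*]\big)\le9\eps^7.
\]
By \eqref{eqDecouple}, $\EE\Theta\le C_K\eps^2$.

Finally we use the bounded differences inequality \cite{McD}: if a function of $m$ independent variables changes by at most $c$ when one variable is changed, then it exceeds its mean by $t$ with probability at most $\exp(-2t^2/(mc^2))$. Changing the parameters of one of the $2N$ strips changes $h$ on a set of measure at most $1/N$, and so changes $\Theta$ by at most $C_K/N$. The choice $t=\eps^2$ completes the proof.
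\end{proof}

\begin{proof}[Proof (of Proposition \ref{propShears})]
Fix $h$ with $\Theta\le C_K\eps^2$. Let $u=2\one_A-1$ and $v=u\circ F$. For $|j|\le2K+1$ we have $\|u\circ R^j-u\|_{L^1}\le C_K\eps^2$. The bound on $\Theta$ therefore gives $\langle u,(\EE U_h)v\rangle\ge1-C_K\eps^2$.

From now on $u$ and $v$ are fixed, and $h$ denotes a new independent copy. We have shown that, for uniform $z$,
\begin{equation}\label{eqAnnealed}
u(z)=v(hz)\quad\text{with probability at least }1-C_K\eps^2.
\end{equation}

The point $w=b^Hz$ is uniform and independent of the parameters, and $v(h^Va^Hw)$ does not involve $b^H$. Hence two independent samples of $b^H$ give the same value of $u((b^H)^{-1}w)$, except with probability $C_K\eps^2$. Let $e(y)$ be the probability of disagreement given that $w$ has height $y$.

Consider a height $y$ whose rescaled value in its row lies in $[\delta,1-\delta]$. Divide $[2\delta,1-2\delta]$ into equal intervals of length between $\eps/8$ and $\eps/4$, and let $J_i$ be the unions of two consecutive ones. By \eqref{eqShears},
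\[
\sum_i\frac1{|J_i|^2}\int_{J_i}\int_{J_i}|u(x,y)-u(x',y)|\,dx\,dx'\le\frac{Ce(y)}{\eps}.
\]
Telescoping, $u(\cdot,y)$ is within $Ce(y)/\eps$ of a constant in $L^1([2\delta,1-2\delta])$. Since $\int e\le C_K\eps^2$, there is a function $u_0(y)=\pm1$ that agrees with $u$ off a set of measure $C\delta$. In the same way, resampling $b^V$, there is $v_0(x)=\pm1$ that agrees with $v$ off a set of measure $C\delta$.

Let $y$ be the second coordinate of $z$, and $x^*$ the first coordinate of $hz$. By \eqref{eqAnnealed}, $u_0(y)=v_0(x^*)$ with probability at least $1-C\delta$. By \eqref{eqShears}, the law of $(x^*,y)$ is within $C\delta$ of Lebesgue measure in total variation. Thus $u_0(y)=v_0(x)$ off a subset of $X$ of measure $C\delta$. It follows that $u_0$, and hence $u$, is constant off a set of measure $C\delta$.
\end{proof}

\section{A connected family of towers}\label{secTowers}

We now start the proof of Theorem \ref{thmPerturb}. We fix $f$ and a small $\delta>0$, and let $\eps$ tend to zero. The outcome of this section is Proposition \ref{propTowers}.

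\subsection{Scales and a first perturbation}

\begin{notation}
With $N=\lceil\eps^{-40}\rceil$ as before, set
\[
n=4N^3,\qquad T_1=N^{1000},\qquad\ell=s(T_1)^{100},\qquad T_2=\lceil\ell^{-C_2}\rceil,
\]
where $C_2\ge200$ is an absolute constant fixed in Section \ref{secProof}. For $i=1,2$ let $P_i,r_i,s_i,\kappa_i$ be given by Notation \ref{notNoise} with $T=T_i$, and let $k_i$ be given by Proposition \ref{propReturns} with $P=P_i$. These random maps are independent. Set
\[
f_0=k_1f,\qquad f_1=f_0\kappa_1,\qquad f_2=k_2f_1.
\]
\end{notation}

All these scales lie between absolute powers of $\eps$. The exponents in the expressions $N^C$ below depend on neither $C_1$ nor $C_2$. As $C_1$ is large, they satisfy $N^C\le\ell^{-1/100}$.

Fix $k_1$ so that $Z_{P_1}(f_0)$ is covered by closed discs with radii summing to at most $1/P_1$. Two discs that meet lie in one disc whose radius is the sum of theirs, so we may assume the discs are disjoint. Their complement $M_0$ is then connected, and $\mu(M\setminus M_0)\lesssim P_1^{-2}$.

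\begin{lemma}\label{lemGood}
For any value of $\kappa_1$, if $z\in M_0$ and $(z,m)$ is $N^{100}$-tame for $f_1$, then $d(f_1^mz,z)\ge r_1/2$.
\end{lemma}

\begin{proof}
Follow the $f_0$-orbit of $z$ until time $m$, or until the derivative first has norm greater than $2N^{100}$. Apply Lemma \ref{lemLinear} to this segment with $P=N^{101}$, $g_j=f_1$, $\eta_0=s_1$ and $\eta_1=N^{-2500}$. Since $(z,m)$ is $N^{100}$-tame for $f_1$, the second alternative cannot occur. So $(z,m)$ is $P_1$-tame for $f_0$, and $d(f_1^mz,f_0^mz)<r_1/2$. The result follows because $z\notin Z_{P_1}(f_0)$.
\end{proof}

We have $[f_1]\le\ell^{-1/50}$ and $d_{C^1}(f_2,f_1)\le\ell^{30}$. Lemma \ref{lemLinear} with $P=\ell^{-1/50}$ therefore gives two facts, which we use without further comment. If $(z,m)$ is $N^C$-tame for $f_1$ and $0\le j\le m$, then on $B(z,\ell^{1/2})$
\begin{equation}\label{eqAffine}
\|Df_1^j-Df_1^j(z)\|\le\ell^{1/4},\qquad d(f_2^j,f_1^j)\le\ell^{29}.
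\end{equation}
The first estimate also holds for tame segments of $f_1^{-1}$.

\subsection{Windows and blocks}

Let $\cN$ be a maximal $\ell$-separated subset of $M_0$. Let $L$, depending only on $f$ and $M$, be a bound for $\|Df_1\|$. For $z\in\cN$ and an interval $I$ of integers, put
\[
\Lambda(z,I)=\max\{\|Df_1^{j-i}(f_1^iz)\|:i,j\in I,\ i\le j\}.
\]

\begin{definition}
The \emph{window} of $z$ starting at $i$ is the shortest interval $I$ starting at $i$ with $\#I=n$ or $\Lambda(z,I)\ge N$. A \emph{double window} is the union of two successive windows. The \emph{block} starting at $i$ is the shortest interval starting at $i$ with $\#I=2n+1$ or $\Lambda(z,I)\ge N^3$.
\end{definition}

A window has $\Lambda\le LN$. A double window satisfies
\begin{equation}\label{eqDouble}
\#I\le2n,\qquad\Lambda(z,I)\le L^3N^2,
\end{equation}
so it is contained in the block with the same starting point. Let $[0,\tau(z)]$ be the union of the first thirteen successive blocks of $z$. Then $\tau(z)\le N^4$ and $\Lambda(z,[0,\tau(z)])\le N^{40}$.

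\begin{definition}
Let $O_z=B(z,40\ell)$. A point $z'\in\cN$ is \emph{related} to $z\in\cN$, with \emph{lag} $j$, if $-\tau(z')\le j\le\tau(z)$ and $f_1^jO_z\cap O_{z'}\ne\emptyset$.

Two sets $D\subset O_z$ and $D'\subset O_{z'}$, attached to $z$ and $z'$, \emph{interfere} if $f_1^iD\cap f_1^{i'}D'\neq\emptyset$ for some $0\le i\le\tau(z)$ and $0\le i'\le\tau(z')$.
\end{definition}

Being related is symmetric and reflexive. If $D$ and $D'$ interfere, then $z'$ is related to $z$ with lag $i-i'$.

\begin{lemma}\label{lemRelated}
Each $z\in\cN$ is related to at most $N^{90}$ points, and to each of them with only one lag.
\end{lemma}

\begin{proof}
Let $z'$ be related to $z$ with lag $j$. Then $\|Df_1^i(z)\|\le2N^{40}$ for $i$ between $0$ and $j$, and $d(f_1^jz,z')\le N^{41}\ell$. For $j\ge0$ this follows from \eqref{eqAffine}. For $j<0$ we apply \eqref{eqAffine} to the reversed orbit segment of $z'$. There are at most $3N^4$ lags and $CN^{82}$ points for each, which gives the count.

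If there were two lags $j<j'$, the segment $(z',j'-j)$ would be $N^{100}$-tame and would return within $N^C\ell$ of $z'$. This contradicts Lemma \ref{lemGood}.
\end{proof}

\subsection{Anchors}

We next choose a sparse family of discs that most orbits visit. Select each point of $\cN$ independently with probability $p=\delta^{-1/2}/T_1$. Discard a selected point if some point of $\cN$ is related both to it and to another selected point.

\begin{notation}
The \emph{anchors} are the discs $B(z,30\ell)$ about the remaining points. Let $\nu$ be their number, and $Y$ the union of the concentric discs $B(z,\ell)$. Set
\[
\mathcal M=\mu\{x:f_2^jx\notin Y\text{ for }0\le j<T_1\}+\delta T_1\ell^2\nu.
\]
\end{notation}

By construction, each point of $\cN$ is related to the centre of at most one anchor.

\begin{lemma}\label{lemAnchors}
We can fix $\kappa_1$ and the anchors so that $\mathcal M\le C\delta^{1/2}$ with probability at least $1/2$ over $k_2$.
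\end{lemma}

\begin{proof}
It suffices to bound the mean of $\mathcal M$ over $\kappa_1$, $k_2$ and the selection. As $\#\cN\le C\ell^{-2}$, the second term has mean at most $C\delta^{1/2}$.

For the first term, apply Proposition \ref{propSimulate} with $g=f_0$ and $g'=k_2f_0$. With probability $1-o(1)$ over $x$ and $\kappa_1$, the points $f_2^jx$, $j<T_1$, lie in $M_0$ and in distinct cores. They are then within $\ell$ of $T_1$ distinct points of $\cN$. The probability that none of these is selected is $(1-p)^{T_1}\le\delta^{1/2}$.

By Lemma \ref{lemRelated}, a given point is selected and then discarded with probability at most $p^2N^{180}$. Since $f_2$ preserves area, the orbit passes within $\ell$ of a discarded point with probability at most $CT_1p^2N^{180}=o(1)$.
\end{proof}

From now on $f_1$ and the anchors are fixed, while $k_2$ remains random.

\subsection{A network in general position}

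In the chart at each $z\in\cN$, take the four sides of $[-10\ell,10\ell]^2$, each prolonged by $\ell$ at both ends. We shall rotate each about its midpoint by an angle at most $10^{-4}$, and translate it in the normal direction by at most $10^{-3}\ell$. The results are called \emph{edges}.

The union of the edges is connected. Indeed, $M_0$ is connected, so any two points of $\cN$ are joined by a chain in $\cN$ with steps of length between $\ell$ and $2\ell$. The quadrilaterals about two consecutive points overlap, and each has a vertex outside the other. Hence their boundaries meet.

For edges $\sigma,\sigma'$ attached to related points with lag $j$, we write
\[
d_{\sigma'}(x)=d(f_1^jx,\sigma')\qquad(x\in\sigma).
\]

\begin{lemma}\label{lemPosition}
The edges can be chosen so that, for each edge $\sigma$:
\begin{enumerate}
\item for $\sigma'\ne\sigma$, the set $\{x\in\sigma:d_{\sigma'}(x)\le\ell^{13/2}\}$ has diameter less than $\ell^6/2$;
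\item for each $x\in\sigma$ there is at most one $\sigma'\ne\sigma$ with $d_{\sigma'}(x)\le\ell^5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the directions one edge at a time. Each edge has at most $4N^{90}$ related edges. We can therefore arrange that, for all distinct related $\sigma$ and $\sigma'$, the image of the direction of $\sigma$ under $Df_1^j(z)$ makes an angle at least $N^{-C}$ with $\sigma'$. By \eqref{eqAffine}, the signed distance from $f_1^jx$ to the line of $\sigma'$ then has derivative at least $N^{-C}$ in absolute value along $\sigma$, whatever the translations. This gives the first property.

Now choose the translations independently and uniformly. Let $\sigma,\sigma',\sigma''$ be distinct, and condition on $\sigma$. A given point of $\sigma$ has both $d_{\sigma'}$ and $d_{\sigma''}$ at most $N^C\ell^5$ with probability at most $N^C\ell^8$. It suffices to test $C\ell^{-4}$ points on $\sigma$, and there are at most $N^C\ell^{-2}$ relevant triples. So the second property fails with probability at most $N^C\ell^2<1$.
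\end{proof}

\begin{notation}
On each edge $\sigma$, mark one point in each of the non-empty sets in the first part of Lemma \ref{lemPosition}. The \emph{junctions} of $\sigma$ are the discs $B(c,\ell^6)$ about the marked points $c$. Its \emph{tubes} are the $\ell^7$-neighbourhoods of the components of $\sigma\setminus\bigcup_cB(c,\ell^6/2)$.

A \emph{region} is an anchor, a tube or a junction. Each region is attached to the point of $\cN$ from which it was built.
\end{notation}

For every $x\in\sigma$, the disc $B(x,\ell^7)$ lies in a tube or a junction of $\sigma$. By the second part of Lemma \ref{lemPosition}, the marked points on an edge are at least $N^{-C}\ell^5$ apart. The areas of all the tubes and junctions sum to at most $C\ell^5$.

\begin{lemma}\label{lemInterfere}
Distinct tubes do not interfere. If $x$ lies on an edge, then $B(x,\ell^6)$ interferes with at most seven regions.
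\end{lemma}

\begin{proof}
Two tubes of the same edge are disjoint, and a point of $\cN$ is related to itself only with lag zero. If a tube of $\sigma$ interfered with a tube of $\sigma'\ne\sigma$, then some point on the central arc of the first would have $d_{\sigma'}\le N^C\ell^7$. This point would be within $\ell^6/2$ of a marked point, which is impossible.

Let $x\in\sigma$. If $B(x,\ell^6)$ interferes with a region of $\sigma'\ne\sigma$, then $d_{\sigma'}(x)\le N^C\ell^6$. So there is at most one such $\sigma'$. By the separation of the marked points, a set of diameter $N^C\ell^6$ meets at most one junction and two tubes of any given edge. This gives at most three regions of $\sigma$, three of $\sigma'$, and one anchor.
\end{proof}

\begin{proposition}\label{propTowers}
To each region $\Omega$, attached to $z$, we can assign a double window $I_\Omega\subset[0,\tau(z)]$ so that the sets
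\[
f_1^i\Omega,\qquad i\in I_\Omega,
\]
are pairwise disjoint over all pairs $(\Omega,i)$. For the anchors, $I_\Omega$ starts at $0$.
\end{proposition}

\begin{proof}
Treat first the anchors, which do not interfere with each other, then the tubes, and then the junctions. By Lemma \ref{lemInterfere}, each region $\Omega$ interferes with at most six earlier ones.

Let $\Omega'$ be one of these, attached to $z'$, and let $j$ be the unique lag. We must keep $I_\Omega$ disjoint from $I_{\Omega'}+j$. This interval contains no block $J$ of $z$. Otherwise $f_1^iz$ and $f_1^{i-j}z'$ would be within $N^C\ell$ of each other for $i\in J$, and \eqref{eqAffine} and \eqref{eqDouble} would give $\#J\le2n$ and $\Lambda(z,J)\le2L^3N^2<N^3$.

Thus $I_{\Omega'}+j$ meets at most two of the thirteen blocks of $z$, and some block meets none of the six intervals. Let $I_\Omega$ be the double window at the start of that block. Different iterates of the same region are disjoint by Lemma \ref{lemRelated}.
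\end{proof}

\section{A nearly ergodic perturbation}\label{secProof}

In this section we place copies of the map of Section \ref{secShears} in the towers, and prove Theorems \ref{thmPerturb} and \ref{thmGeneric}.

\subsection{Cells}

To a window $I$ of $z$ we associate a parallelogram in the chart at $z$, defined up to translation and scaling, together with an affine parametrisation by $X$. There are two cases.

\begin{enumerate}
\item If $\Lambda(z,I)<N$, so that $\#I=n$, we ask that its image under $Df_1^{\min I}(z)$ be a square.
\item Otherwise choose $i<j$ in $I$ with $\|Df_1^{j-i}(f_1^iz)\|\in[N,LN]$. We ask that its image under $Df_1^i(z)$ be a rectangle, whose $x$-side is the direction most expanded by $Df_1^{j-i}(f_1^iz)$ and whose $y$-side is $N$ times as long.
\end{enumerate}

In the second case, the rows are squares at time $i$, and the columns are rectangles of aspect ratio at most $L^2$ at time $j$. In both cases the parametrisation has condition number at most $N^C$.

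Let $\Omega$ be a region, and let $\mathsf P,\mathsf P'$ be the parallelograms of the first and second windows of $I_\Omega$. Scale $\mathsf P$ to have diameter $\ell^8$, and use for the moment affine coordinates in which it is the unit square. Scale $\mathsf P'$, and order the two axes, so that its horizontal width is $1/100$ and its vertical width is no greater. Let $\omega\le1/100$ be the length of the vertical chord through its centre. This is its longest vertical chord, and its area is at least $\omega/200$.

\begin{notation}
The \emph{bricks} of $\Omega$ are the squares $(i,i+1)\times(j+\frac i2,j+\frac i2+1)$, and its \emph{ties} are the open translates of $\mathsf P'$ centred at $(i,j\omega)$, where $i,j\in\ZZ$. We keep only those contained in $\Omega$. Bricks belong to the first window and ties to the second.

If $\mathsf B$ is a brick or a tie with window $I$, we call $B=f_1^{\min I}\mathsf B$ a \emph{cell}.
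\end{notation}

The bricks of a region are disjoint, and so are its ties. By Proposition \ref{propTowers}, all the sets $f_1^i\mathsf B$ with $i\in I$ are disjoint. Each cell has diameter at most $N^C\ell^8$ and area at least $\ell^{18}$.

Each cell $B$ is parametrised by $X$ with constant Jacobian. Let $h_B$ be a copy of the random map of Section \ref{secShears}, transported to $B$. We take these copies independent of each other and of $k_2$. From now on we write
\[
h=\prod_Bh_B,\qquad G=f_2h.
\]
The map $h$ is not close to the identity in $C^1$, but this is corrected by a conjugacy.

\begin{lemma}\label{lemSpread}
There are Hamiltonian maps $\Psi$ and $\Phi$ with
\[
\Psi f_1h\Psi^{-1}=f_1\Phi,\qquad d_{C^1}(\Phi,\id)\lesssim\eps,\qquad[\Psi],[\Phi],[h]\le\ell^{-C},
\]
where $C$ does not depend on $C_2$.
\end{lemma}

\begin{proof}
Consider a brick or tie $\mathsf B$ with window $I=[t,t']$. Let $\psi_i:X\to f_1^i\mathsf B$ be the induced parametrisations. We factor the corresponding map $b^Va^Va^Hb^H$ of $X$ as $\varphi_{t'}\cdots\varphi_t$, in such a way that each $\psi_i\varphi_i\psi_i^{-1}$ is within $O(\eps)$ of the identity in $C^1$. By \eqref{eqAffine} it is enough to check this with $\psi_i$ replaced by its linearisation.

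In the first case, split each of the four flows into $n/4=N^3$ equal time steps. The fields have $C^1$ norm $O(\eps N)$ on $X$, so each step is within $O(\eps N^{-2})$ of the identity. The condition number of each linearisation is at most $N^2$, which gives the bound.

In the second case, take $\varphi_i=h^H$ and $\varphi_j=h^V$ at the two chosen times, and the identity at the other times. The rows at time $i$ and the columns at time $j$ are rectangles of bounded aspect ratio. So the bound follows from the one for $a$ and $b$.

Now define, on $f_1^i\mathsf B$,
\[
\Phi=\psi_i\varphi_i\psi_i^{-1}\quad(t\le i\le t'),\qquad
\Psi=\psi_i(\varphi_{t'}\cdots\varphi_i)^{-1}\psi_i^{-1}\quad(t<i\le t'),
\]
and let both maps be the identity elsewhere. Since $f_1\psi_i=\psi_{i+1}$ and the levels are disjoint, the identity $\Psi f_1h=f_1\Phi\Psi$ holds on each level and on their complement. On each level these maps are conjugates, by $\psi_i$, of compositions of at most four compactly supported Hamiltonian flows with $C^2$ norms at most $N^C$. This gives the remaining assertions.
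\end{proof}

We now fix $C_2$ so large that $[f_1h],[G]\le T_2$, and that $\Psi k_2\Psi^{-1}$ and $\Psi\kappa_2\Psi^{-1}$ are within $\eps$ of the identity in $C^1$. This is possible because $k_2$ and $\kappa_2$ are within $1/T_2$ of the identity in $C^1$, and the exponent in Lemma \ref{lemSpread} does not depend on $C_2$.

\subsection{Nearly invariant sets}

Subdivide each square of Notation \ref{notNoise}, with $T=T_2$, into \emph{subsquares} of side $T_2^{-9}s_2$. Let $\cP$ be the partition of $M$ into these subsquares and the remainder. It has at most $\eps^{-K}$ atoms, for an absolute constant $K$.

For a cell $B$, the first return map of $G$ to $B$ is $F_Bh_B$, where $F_B$ is the first return map of $Gh_B^{-1}$. This transformation is independent of $h_B$, so we may apply Proposition \ref{propShears} conditionally on it. There are at most $\ell^{-18}$ cells. By that proposition, Lemma \ref{lemAnchors}, and Proposition \ref{propReturns} applied conditionally on $h$, we can fix $k_2$ and $h$ so that:

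\begin{enumerate}
\item[(a)] the conclusion of Proposition \ref{propShears} holds in every cell $B$, for $F_B$ and the restriction of $\cP$;
\item[(b)] $\mathcal M\le C\delta^{1/2}$;
\item[(c)] $\mu(Z_{P_2}(G))\le T_2^{-3}$.
\end{enumerate}

\begin{proposition}\label{propSets}
If $A$ is a union of atoms of $\cP$ and $\mu(A\sd G^{-1}A)\le\ell^{20}$, then
\[
\min(\mu(A),1-\mu(A))\le C\delta^{1/2}.
\]
\end{proposition}

\begin{proof}
We say that a set has \emph{label} $c\in\{0,1\}$ if the density of $A$ in it is within $C\delta$ of $c$. The absolute constant $C$ will increase a bounded number of times, and $\delta$ is small.

\emph{Step 1: cells.} The levels of the first return tower of $G$ over a cell $B$ are disjoint. Hence
\[
\int_B|\one_A\circ F_Bh_B-\one_A|\,d\mu\le\mu(A\sd G^{-1}A)\le\eps^2\mu(B).
\]
By (a), every cell has a label. Since $f_2=Gh^{-1}$, we have
\begin{equation}\label{eqErrors}
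A\sd f_2^{-1}A\subset E_1\cup E_2,\qquad E_1=A\sd hA,\quad E_2=h(A\sd G^{-1}A).
\end{equation}
The set $E_1$ lies in the cells and has density at most $C\delta$ in each, while $\mu(E_2)\le\ell^{20}$.

\emph{Step 2: adjacent bricks.} Let $\mathsf B_1,\mathsf B_2$ be bricks of a region $\Omega$ that share part of a vertical side and lie at distance at least $\ell^7/4$ from $\partial\Omega$. We show that their cells have the same label.

Let $t<t'$ be the starting times of the two windows. For $t<i<t'$ the set $f_2^{i-t}(f_1^t\mathsf B_1)$ lies in $f_1^i\Omega$, which meets no cell. By \eqref{eqErrors}, $f_2^{t'-t}(f_1^t\mathsf B_1)$ has the same label as the cell $f_1^t\mathsf B_1$. By \eqref{eqAffine}, it differs from $f_1^{t'}\mathsf B_1$ by a proportion $o(1)$ of its area. So $f_1^{t'}\mathsf B_1$ has that label too, and the same applies to $\mathsf B_2$.

In the coordinates in which bricks have area one, the common side has length $1/2$. The ties centred on it and contained in $\overline{\mathsf B_1\cup\mathsf B_2}$ have total area at least $1/500$. Each has half of its area in each brick, and its cell has a label. If the labels of the two bricks differed, then on half of each tie the function $\one_A\circ f_1^{t'}$ would disagree either with the label of the tie or with that of the brick. This would give $1/1000\le C\delta$, which is false.

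\emph{Step 3: the network.} Let $W$ be the union of the edges and of the closed discs of radius $20\ell$ concentric with the anchors. Each such disc contains edges, so $W$ is connected. We claim that $D=B(x,\ell^7/2)$ has a label for every $x\in W$.

If $x$ lies in one of these closed discs, let $\Omega$ be its anchor. Otherwise $x$ lies on an edge, and we let $\Omega$ be a region of that edge containing $B(x,\ell^7)$. Let $t=\min I_\Omega$. By Step 2, the cells of all the bricks near $D$ have the same label. Up to a null set, $f_2^tD$ is covered by such cells, of total area at most $C\mu(D)$. So $f_2^tD$ has a label. For an anchor $t=0$, and the claim follows.

In the other case we compare $D$ with $f_2^tD$ using \eqref{eqErrors}. For $0\le j<t$, every cell meeting $f_2^jD$ lies in $f_1^jB(x,\ell^7)$. Hence $\mu(E_1\cap f_2^jD)\le C\delta\mu(D)$. By Lemmas \ref{lemRelated} and \ref{lemInterfere}, there is such a cell for at most fourteen values of $j$. The set $E_2$ contributes at most $N^4\ell^{20}=o(\mu(D))$. This proves the claim.

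The density of $A$ in $B(x,\ell^7/2)$ is continuous in $x$, and on $W$ it avoids the value $1/2$. The label is therefore constant on $W$. Replacing $A$ by its complement if necessary, we may assume that it is $0$. By covering $Y$ with such discs we obtain $\mu(A\cap Y)\le C\delta\ell^2\nu$.

\emph{Step 4: the rest of the surface.} If $x\in A$ and its $f_2$-orbit enters $Y$ before time $T_1$, then before that time the orbit meets $E_1\cup E_2\cup(A\cap Y)$. Counting the cells of the anchors and of the other regions separately gives $\mu(E_1)\le C\delta\ell^2\nu+C\ell^5$. Thus, by (b),
\[
\mu(A)\le\mathcal M+T_1(C\delta\ell^2\nu+C\ell^5)\le C\delta^{1/2}.\qedhere
\]
\end{proof}

\subsection{Birkhoff averages}

It remains to add the finest noise $\kappa_2$.

\begin{proof}[Proof (of Theorem \ref{thmPerturb})]
Write $T=T_2$. Let $(x_j)$ be the chain of $G$ with noise $\kappa_2$, and let $\mathcal K$ be its Markov operator. Put $\phi_0=\phi\circ\Psi$. For an integer $m\ge T^{1/2}$ let
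\[
u=u_m=\frac1m\sum_{j=0}^{m-1}\mathcal K^j\phi_0.
\]
Then $|u|\le1$, $\int u\,d\mu=0$, and
\[
\EE|u(x_1)-u(x_0)|^2=2\langle u,u-\mathcal Ku\rangle\le4/m.
\]
Let $A_t=\{u>t\}$. Since
\[
\int_{-1}^1\EE|\one_{A_t}(x_1)-\one_{A_t}(x_0)|\,dt=\EE|u(x_1)-u(x_0)|\le2T^{-1/4},
\]
the integrand is at most $T^{-1/8}$ for $t$ outside a set of measure $2T^{-1/8}$.

Fix such a $t$ and write $A=A_t$. If $S$ is a subsquare of a core and $x\in S$, then the law of $\kappa_2x$ has density $1/(4\mu(S))$ on $S$. Let $\rho_S$ and $\rho_S'$ be the densities of $A$ and $G^{-1}A$ in $S$. Summing over the subsquares of the cores,
\[
\sum_S\mu(S)\big(\rho_S(1-\rho_S')+\rho_S'(1-\rho_S)\big)\le4T^{-1/8}.
\]
Let $A^\sharp$ be the union of those $S$ with $\rho_S>1/2$. It follows that
\[
\mu(A\sd A^\sharp)+\mu(G^{-1}A\sd A^\sharp)\lesssim T^{-1/8}\le\ell^{25}.
\]
So Proposition \ref{propSets} applies to $A^\sharp$, and $\mu(A_t)(1-\mu(A_t))\le C\delta^{1/2}$. Integrating in $t$,
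\[
\|u_m\|_{L^1}\le\iint|u(x)-u(y)|\,d\mu\,d\mu=2\int_{-1}^1\mu(A_t)(1-\mu(A_t))\,dt\le C\delta^{1/2}.
\]
Expanding the square, and bounding the terms with $m<T^{1/2}$ trivially, we get
\[
\EE\Big|\frac1T\sum_{j=0}^{T-1}\phi_0(x_j)\Big|^2\le\frac2{T^2}\sum_{m=1}^Tm\,\langle\phi_0,u_m\rangle\le C\delta^{1/2}.
\]

By (c), Proposition \ref{propSimulate} applies with $g=g'=G$. Hence there is a value of $\kappa_2$ for which
\[
\Big\|\frac1T\sum_{j=0}^{T-1}\phi_0\circ(G\kappa_2)^j\Big\|_{L^2}^2\le C\delta^{1/2}+\frac1T.
\]
We choose $\delta$ at the outset so that the right-hand side is at most $\eta^2$ for small $\eps$. Set
\[
g=\Psi G\kappa_2\Psi^{-1}=(\Psi k_2\Psi^{-1})\,k_1\,f\,\kappa_1\,\Phi\,(\Psi\kappa_2\Psi^{-1}).
\]
Since $\Psi$ preserves area, $g$ satisfies the required estimate for $\phi$. Each factor other than $f$ is Hamiltonian, is within $O(\eps)$ of the identity in $C^1$, and has $C^2$ norm at most $\eps^{-C}$. Also $T\le\eps^{-C}$. Carrying out the construction with $\eps^2$ in place of $\eps$ removes the implied constant.
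\end{proof}

The main theorem now follows from a category argument.

\begin{proof}[Proof (of Theorem \ref{thmGeneric})]
Let $\alpha_0=1/(1+C_*)$ and $0\le\alpha<\alpha_0$. For continuous $\phi:M\to[-1,1]$ of mean zero and $\eta>0$, let $\mathcal O(\phi,\eta)$ be the set of $g\in\cD^{1+\alpha}$ such that
\[
\Big\|\frac1T\sum_{j=0}^{T-1}\phi\circ g^j\Big\|_{L^2}<\eta\quad\text{for some }T.
\]
This set is open. If $f$ is smooth and $g$ is given by Theorem \ref{thmPerturb} with $\eta/2$, then interpolation between $C^1$ and $C^2$ gives
\[
d_{C^{1+\alpha}}(g,f)\lesssim\eps^{1-\alpha}\eps^{-C_*\alpha}\longrightarrow0\quad\text{as }\eps\to0.
\]
So $\mathcal O(\phi,\eta)$ is dense.

Intersect these sets over rational $\eta$ and a countable dense family of $\phi$. The projection of $\phi$ onto the $g$-invariant functions has norm no greater than that of any of its Birkhoff averages. By the mean ergodic theorem, the intersection is therefore exactly the set of ergodic elements. It is a dense $G_\delta$ by Baire's theorem. If $f$ is Hamiltonian then so is $g$, and the same argument applies in $\mathcal H^{1+\alpha}$.
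\end{proof}

\appendix
\section{Appendix}

\begin{lemma}\label{lemLinear}
Let $P$ be large, let $[g]\le P$, and let $(x,m)$ be $P$-tame for $g$. Let $0<\eta_0\le\eta_1\le P^{-20}$. For $0\le j<m$ let $g_j:B(g^jx,P^4\eta_0)\to M$ be of class $C^1$, within $\eta_0$ of $g$ in $C^0$ and within $\eta_1$ of $g$ in $C^1$. Put $\Gamma_j=g_{j-1}\cdots g_0$. If $d(y,x)\le\eta_0$ then, for $0\le j\le m$,
\[
d(\Gamma_jy,g^jx)<P^4\eta_0,\qquad\|D\Gamma_j(y)-Dg^j(x)\|\le P^{10}\eta_1.
\]
\end{lemma}

\begin{proof}
Use the charts at the points $g^jx$. Let $y_j$ represent $\Gamma_jy$, and let $A_j=Dg(g^jx)$. Every product of consecutive $A_j$ has norm at most $P^2$. As long as $|y_j|\le P^4\eta_0$ we have
\[
y_{j+1}=A_jy_j+O(\eta_0+P|y_j|^2)=A_jy_j+O(\eta_0).
\]
By induction $|y_j|\lesssim P^3\eta_0$, which gives the first estimate.

It follows that $B_j=Dg_j(y_j)$ satisfies $\|B_j-A_j\|\lesssim P^4\eta_1$. Now
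\[
B_{j-1}\cdots B_0-A_{j-1}\cdots A_0=\sum_{i<j}A_{j-1}\cdots A_{i+1}(B_i-A_i)B_{i-1}\cdots B_0.
\]
If $\|B_{i-1}\cdots B_0\|\le2P$ for all $i<j$, the right-hand side is $O(P^8\eta_1)$. This closes a second induction and gives the second estimate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AYZ} N. Alon, R. Yuster and U. Zwick, Color-coding, \emph{J. ACM} 42 (1995), 844--856.

\bibitem{ACW} A. Avila, S. Crovisier and A. Wilkinson, Diffeomorphisms with positive metric entropy, \emph{Publ. Math. IH\'ES} 124 (2016), 319--347.

\bibitem{BCZG} A. Blumenthal, M. Coti Zelati and R. S. Gvalani, Exponential mixing for random dynamical systems and an example of Pierrehumbert, arXiv:2204.13651.

\bibitem{Bochi} J. Bochi, Genericity of zero Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} 22 (2002), 1667--1696.

\bibitem{BC} C. Bonatti and S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, \emph{Invent. Math.} 158 (2004), 33--104.

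\bibitem{dlPG} V. H. de la Pe\~na and E. Gin\'e, \emph{Decoupling: From Dependence to Independence}, Springer, 1999.

\bibitem{DD} J. DeWitt and D. Dolgopyat, On equivalence of quenched and annealed statistical properties for conservative IID random dynamical systems, arXiv:2509.04740.

\bibitem{DFO} D. Dolgopyat, B. Fayad and A. Okunev, Long-time stochasticity for periodic iterations of random surface maps, arXiv:2610.42083.

\bibitem{DKK} D. Dolgopyat, V. Kaloshin and L. Koralov, Sample path properties of the stochastic flows, \emph{Ann. Probab.} 32 (2004), 1--27.

\bibitem{C1} \emph{Generic ergodicity of volume-preserving $C^1$ diffeomorphisms}, preprint, arXiv:2612.44215.

\bibitem{Herman} M. R. Herman, Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, Vol. 1, \emph{Ast\'erisque} 103--104 (1983).

\bibitem{KH} V. Yu. Kaloshin and B. R. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, \emph{Ann. of Math.} 165 (2007), 89--170.

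\bibitem{McD} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics 1989}, Cambridge University Press, 1989, 148--188.

\bibitem{Moser} J. Moser, On invariant curves of area-preserving mappings of an annulus, \emph{Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II} (1962), 1--20.

\bibitem{OU} J. C. Oxtoby and S. M. Ulam, Measure-preserving homeomorphisms and metrical transitivity, \emph{Ann. of Math.} 42 (1941), 874--920.

\bibitem{Pugh} C. C. Pugh, The closing lemma, \emph{Amer. J. Math.} 89 (1967), 956--1009.

\bibitem{Zehnder} E. Zehnder, Note on smoothing symplectic and volume-preserving diffeomorphisms, in \emph{Geometry and Topology}, Lecture Notes in Math. 597, Springer, 1977, 828--854.

\end{thebibliography}

\end{document}
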